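\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\vphi}{\varphi}
\newcommand{\bx}{{\bf x}}
\newcommand{\bn}{{\bf n}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cR}{{\cal R}}
\renewcommand{\Re}{\operatorname{Re}}
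\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{\textbf{Failure of reducibility and of KAM theory for wave equations on a class of compact manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We construct a compact analytic Riemannian manifold, a nilmanifold of dimension $7$, on which three basic conclusions of the perturbation theory of wave equations fail and cannot be recovered by excluding a small set of parameters. First, the generic smooth solution of
$$
\partial_{tt}v-\Delta v+mv+\e\cos(kx-\omega t)\,v=0 ,
$$
where $x$ is an angular coordinate, has unbounded energy, with a polynomial lower bound along a sequence of times, for \emph{every} $m$, \emph{every} $\e\neq0$ and \emph{every} $\omega\in(0,k)$. Hence the equation is not reducible. Second, if a generic smooth periodic force is added, then for all these parameters there is no periodic, quasi-periodic or even $L^2$-bounded solution. This answers negatively, for wave equations, a question of Berti, Corsi and Procesi. Both statements hold for a suitable metric on every closed manifold of dimension $d\geq15$, in particular on $\T^d$. Third, for all but countably many masses and all $s\geq50$, the cubic Klein-Gordon equation on the nilmanifold has solutions whose $H^s$ norm passes from $\e$ to $\e^{-s}$ in time $\e^{-32}$. Thus almost global Sobolev stability is false on general compact manifolds.

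\tableofcontents

\section{Introduction and main results}

This paper concerns the Klein-Gordon equation
\begin{equation}\label{lin}
\partial_{tt}v-\Delta v+mv+\e V(\omega t,\cdot)\,v=0
\end{equation}
on a closed Riemannian manifold $\cM$, together with its forced and nonlinear versions. Here $\Delta$ is the Laplace-Beltrami operator, $\T:=\R/2\pi\Z$, $\omega\in\R^\nu$, and $V$ is a smooth real function on $\T^\nu\times\cM$. KAM theory aims to show that, for small $\e$ and most values of the parameters, such equations behave like the unperturbed one. The known proofs use special information on the spectrum of $\cM$. We show that some assumption on $\cM$ is necessary.

The basic example is a quotient $\cN$ of $\R^3_{\bx}\times\R^4_\eta$, described in Section \ref{sec:man}, whose Laplacian is
\begin{equation}\label{lap}
\Delta=\sum_{i=1}^3\partial_{x_i}^2+\sum_{j=0}^3Y_j^2,\qquad Y_j:=\sum_{i=0}^ja_{j-i}(\bx)\,\partial_{\eta_i},
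\end{equation}
\begin{equation}\label{aj}
a_0:=1,\qquad a_1:=x_1,\qquad a_2:=x_2+\tfrac12x_1^2,\qquad a_3:=x_3+x_1x_2+\tfrac16x_1^3 .
\end{equation}
The coordinate $x:=x_3$ defines a map $\cN\to\T$. We call $\cM$ \emph{admissible} if it is $\cN$, or if it contains an isometric copy of the tube $\cN\times\{|\zeta|<2\}$ defined in Section \ref{sec:adm}. \emph{Every closed manifold of dimension $d\geq15$ has an admissible metric} (Lemma \ref{lem:emb}). In the second case a potential $V(\vphi,x)$ is regarded as a function on $\T^\nu\times\cM$ after multiplication by a fixed cut-off in $\zeta$, equal to $1$ for $|\zeta|\leq1$.

We write $v[t]:=(v(t),\partial_tv(t))$ and denote by $\|\cdot\|_s$ the norm of $\cH^s:=H^s(\cM)\times H^{s-1}(\cM)$.

\begin{theorem}\label{thm:growth}
Let $\cM$ be admissible and $m\in\R$. Assume one of the following.

\noindent
$(i)$ $\nu=1$, $V=\cos(kx-\vphi)$ with $k\geq1$ an integer, $\e\neq0$ and $\omega\in(0,k)$.

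\noindent
$(ii)$ $V(\vphi,x)$ is a real trigonometric polynomial on $\T^{\nu+1}$ with a nonzero Fourier coefficient at a primitive vector $(\ell_*,k_*)\in\Z^\nu\times\Z$, the set $\Omega\subset\{0<|\omega\cdot\ell_*|<|k_*|\}$ is compact, $0<|\e|<\e_0$ with $\e_0=\e_0(V,\Omega)$ small enough, and $\omega\in\Omega$ avoids a certain null set which depends only on $(\ell_*,k_*)$.

\noindent
Then, for a residual set of initial data in ${\cal C}^\infty(\cM,\R)^2$, the solution of \eqref{lin} satisfies
\begin{equation}\label{growth}
\limsup_{t\to+\infty}\ t^{-\frac{2s-1}{6}}\,\|v[t]\|_s>0\qquad\forall s>\tfrac12 .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Under these assumptions \eqref{lin} is not reducible in any $\cH^s$, $s>\frac12$: no time dependent linear change of variables, uniformly bounded together with its inverse, conjugates it to an equation with norm preserving flow.
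\end{corollary}

Periodic and quasi-periodic solutions can often be constructed without reducibility. On admissible manifolds they need not exist at all.

\begin{theorem}\label{thm:forced}
Let $\cM$ be admissible and $k\geq1$ an integer. There is a residual set of functions $g\in{\cal C}^\infty(\T\times\cM,\R)$ such that, for all $m\in\R$, all $\e\neq0$ and all $\omega\in(0,k)$, the equation
\begin{equation}\label{forced}
\partial_{tt}v-\Delta v+mv=\e f(\omega t,\cdot,v),\qquad f(\vphi,\cdot,v):=g(\vphi,\cdot)-\cos(kx-\vphi)\,v,
\end{equation}
has no distributional solution in $L^\infty(\R_+,L^2(\cM))$. In particular it has no periodic or quasi-periodic solution of finite energy.
\end{theorem}

The moving potential can also be produced by the solution of an autonomous equation.

\begin{theorem}\label{thm:nonlin}
For all $m>0$ outside a countable set and all $s\geq50$ there is $\e_0>0$ with the following property. For every $\e\in(0,\e_0)$ the equation
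\begin{equation}\label{nlkg}
\partial_{tt}v-\Delta v+mv+v^3=0\qquad\text{on }\cN
\end{equation}
has a smooth real solution on an interval $[0,T_\e]$ such that
$$
\|v[0]\|_s\leq\e,\qquad \|v(T_\e)\|_{H^s}\geq\e^{-s},\qquad T_\e\leq\e^{-32}.
$$
\end{theorem}

\begin{remark}
The numbers $15$, $32$, $50$ are not optimized. What matters in Theorem \ref{thm:nonlin} is that the exponent of the time does not depend on $s$. The proofs use that the potential depends on the space variable only through $x$, at least on the tube. Nothing is claimed about flat tori or about dimensions below $7$.
\end{remark}

Let us place these statements in the literature. Reducibility in higher dimension was first proved by Eliasson-Kuksin \cite{EK} for the Schr\"odinger equation on $\T^d$. For wave equations the differences of the frequencies are in general dense, and the second order Melnikov conditions can only be imposed with a loss of derivatives. Montalto \cite{M} overcame this on the flat torus for perturbations $a(\omega t)\Delta+{\cal R}(\omega t)$ with ${\cal R}$ of finite rank, and singled out multiplicative potentials as the open case. We also mention Gr\'ebert-Paturel \cite{GP} on spheres and Berti-Feola-Procesi-Terracina \cite{BFPT} on the circle. In the opposite direction, Delort \cite{D} and Maspero \cite{Ma1,Ma2} obtained polynomial growth of Sobolev norms for periodic perturbations of operators with equally spaced spectrum. There the frequency is exactly resonant with the spacing, so these examples are compatible with KAM theory. In Theorem \ref{thm:growth} the unstable frequencies fill a set of positive measure which does not shrink with $\e$.

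For forced equations $\partial_{tt}v-\Delta v+mv=\e f(\omega t,\cdot,v)$, the multiscale method of Bourgain \cite{B} gives quasi-periodic solutions on $\T^d$, see Berti-Bolle \cite{BB}. Periodic solutions were found on Zoll manifolds in \cite{BBP}, and on compact Lie groups and their homogeneous spaces in \cite{BP}. On the latter manifolds, Berti-Corsi-Procesi \cite{BCP} proved that quasi-periodic solutions exist for every smooth $f$ and a set of frequencies of asymptotically full measure. They ask whether this is true on every compact Riemannian manifold, and note that the problem is open even for periodic solutions. Theorem \ref{thm:forced} shows that it is not, already for $f$ affine in $v$.

For autonomous equations on Zoll manifolds, Bambusi-Delort-Gr\'ebert-Szeftel \cite{BDGS} proved almost global stability: for almost every mass, every $r$ and $s$ large, solutions of size $\e$ in $\cH^s$ remain of size $\e$ for $|t|\leq\e^{-r}$. Recently Bambusi-Bernier-Gr\'ebert-Imekraz \cite{BBGI} proved existence for such times on every closed manifold, with control of a lower Sobolev norm only. They leave open whether the $\cH^s$ norm even stays of order one. Theorem \ref{thm:nonlin} shows that it need not.

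\medskip
The proof has three ingredients.

\smallskip\noindent
{\it Sublinear confinement.} On an invariant subspace of $L^2(\cN)$, the operator $-\Delta$ becomes the Schr\"odinger operator $-\Delta_\bx+\sum a_j(\bx)^2$ on $\R^3$. Its potential has a narrow valley along the curve $(y,-y^2/2,y^3/3)$, where it equals $1+y^2\simeq x^{2/3}$. Along the valley the energy tends to infinity, while the force in the $x$ direction tends to zero.

\smallskip\noindent
{\it Transport by a moving lattice.} A periodic potential moving at speed $c<1$ opens a gap in the Bloch spectrum. However small the gap is, far along the valley the force is too weak to cause transitions across it. A wave in the first band is then carried to infinity with speed $c$. At time $t$ it has $x\simeq t$, so its frequency on $\cN$ is of order $t^{1/3}$. No arithmetic condition on $c$ is involved. Transport by a sliding lattice is the idea of the Thouless pump \cite{T}; related mechanisms in physics are the surfatron \cite{KD} and the energy pumps of \cite{MRH}. We make it rigorous by a two-scale expansion in the spirit of \cite{Bu,GRT}, with explicit dependence on the gap.

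\smallskip\noindent
{\it Flux.} The construction gives time periodic approximate solutions which carry a nonzero flux towards infinite frequency. A periodic solution in $L^2$ cannot do so, and this is the obstruction behind Theorem \ref{thm:forced}. The use of approximate null solutions and of Baire's theorem to disprove solvability goes back to H\"ormander \cite{H}.

\medskip
Section \ref{sec:man} describes the manifolds. Sections \ref{sec:wkb} and \ref{sec:packets} contain the construction of the approximate solutions. The three theorems are proved in Sections \ref{sec:p1}, \ref{sec:p2}, \ref{sec:p3}, and the Appendix contains the facts about Hill operators that we use.

\section{Manifolds and function spaces}\label{sec:man}

\subsection{The nilmanifold}
Let ${\bf e}_0,\dots,{\bf e}_3$ be the standard basis of $\R^4$ and let ${\sf N}$ be the shift, ${\sf N}{\bf e}_j={\bf e}_{j+1}$, ${\sf N}{\bf e}_3=0$. With the polynomials \eqref{aj},
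$$
A(\bx):=\exp(x_1{\sf N}+x_2{\sf N}^2+x_3{\sf N}^3)=\sum_{j=0}^3a_j(\bx){\sf N}^j,\qquad a(\bx):=A(\bx){\bf e}_0=(a_0,\dots,a_3),
$$
and $A(\bx+\bx')=A(\bx)A(\bx')$. Put $\mu:=(\pi/3)^{1/3}>1$ and
$$
\Gamma:=\prod_{j=1}^36\mu^j\Z,\qquad {\cal Z}:=\prod_{j=0}^3\mu^j\Z,\qquad{\cal Z}^*:=\prod_{j=0}^32\pi\mu^{-j}\Z .
$$
For $\bn\in\Gamma$ one has $a_j(\bn)\in\mu^j\Z$, so $A(\bn)$ preserves ${\cal Z}$ and $A(\bn)^T$ preserves ${\cal Z}^*$. We define $\cN$ as the quotient of $\R^3\times(\R^4/{\cal Z}^*)$ by the free action
$$
(\bx,\eta)\mapsto(\bx+\bn,A(\bn)^T\eta),\qquad\bn\in\Gamma .
$$
It is a compact quotient of the nilpotent group $\R^3\ltimes\R^4$. Since $6\mu^3=2\pi$, the coordinate $x=x_3$ is defined modulo $2\pi$. The fields $\partial_{x_i}$ and $Y_j=\sum_iA(\bx)_{ji}\partial_{\eta_i}$ are invariant under the action, and we declare them orthonormal. The volume is $d\bx\,d\eta$ and the fields are divergence free, so the Laplacian is \eqref{lap}. We rescale the measure so that the fibre $\R^4/{\cal Z}^*$ has mass one.

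\begin{lemma}\label{lem:spec}
Write $L^2(\cN)=L^2(\T_x)\oplus L^2_\perp$, the first space consisting of the functions of $x$ alone. All eigenvalues of $-\Delta$ on $L^2_\perp$ are larger than $1$.
\end{lemma}
\begin{proof}
On functions independent of $\eta$ the eigenvalues are $\mu^4k_1^2+\mu^2k_2^2+k_3^2$, $k_i\in\Z$, and on $L^2_\perp$ we have $(k_1,k_2)\neq0$. On the mode $e^{\ii\xi\cdot\eta}$, $\xi\in{\cal Z}\setminus\{0\}$, the operator $-\sum Y_j^2$ acts as $|A(\bx)\xi|^2$. If $\xi_0=0$ this is at least $\mu^2$, because $A(\bx)$ does not change the first nonzero component of $\xi$. If $\xi_0\neq0$ it is at least $1+(\xi_1+\xi_0x_1)^2$, which exceeds $1$ almost everywhere.
\end{proof}

\subsection{Admissible manifolds}\label{sec:adm}
On $\cN\times\R^{d-7}_\zeta$ consider the metric with orthonormal frame
$$
\partial_{x_i},\quad\partial_{\zeta_i},\quad\langle\zeta\rangle^{-1}Y_0,\quad\langle\zeta\rangle Y_1,\quad Y_2,\quad Y_3,\qquad\langle\zeta\rangle:=(1+|\zeta|^2)^{1/2}.
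$$
The volume is the product volume, and the Laplacian is again the sum of the squares of these fields. The \emph{tube} is the subset $\{|\zeta|<2\}$. The case $\cM=\cN$ is included below by taking $d=7$ and omitting $\zeta$.

\begin{lemma}\label{lem:emb}
Every closed manifold of dimension $d\geq15$ has an admissible smooth metric.
\end{lemma}
\begin{proof}
By Whitney's theorem $\cN$ embeds in a coordinate ball. Since $\cN$ is parallelizable, its normal bundle is stably trivial. It is therefore trivial, as its rank $d-7$ exceeds $\dim\cN$. A tubular neighbourhood is thus diffeomorphic to $\cN\times\R^{d-7}$, and we glue the above metric to an arbitrary one in the region $2<|\zeta|<3$.
\end{proof}

Changing the signs of $x_1,x_3,\eta_1,\eta_3$ defines an isometry of the tube. Hence we are free to replace the coordinate $x$ by $-x$.

\subsection{Reduction to a Schr\"odinger operator}
Put $n:=d-5$ and $X:=(x_1,x_2,\zeta)\in\R^n$. For an integer $q\geq1$ and $F\in L^2(\R_x\times\R^n_X)$ supported in $|\zeta|\leq1$, define
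$$
\Theta_qF(\bx,\eta,\zeta):=\sum_{\bn\in\Gamma}F(\bx+\bn,\zeta)\,e^{\ii q\,a(\bn)\cdot\eta},
$$
and extend by zero outside the tube. This function is invariant under $\Gamma$, because $A(\bn')a(\bn)=a(\bn+\bn')$. The frequencies $qa(\bn)\in{\cal Z}$ are distinct and have first component $q$. By Parseval's identity $\Theta_q$ is an isometry into $L^2(\cM)$. The ranges of the $\Theta_q$ are orthogonal to each other, to their complex conjugates and to the functions independent of $\eta$.

Differentiating term by term, we find
\begin{equation}\label{theta}
Y_j\Theta_qF=\Theta_q(\ii qa_jF),\qquad-\Delta\Theta_qF=\Theta_q{\cal A}_qF,\qquad{\cal A}_q:=-\partial_x^2-\Delta_X+q^2W,
\end{equation}
whenever the right hand sides are in $L^2$, where
$$
W:=\langle\zeta\rangle^{-2}+\langle\zeta\rangle^2a_1^2+a_2^2+a_3^2 .
$$
Moreover $\Theta_q$ commutes with multiplication by $2\pi$-periodic functions of $x$. For even integers $s\geq0$, \eqref{theta} gives
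\begin{equation}\label{sob}
\|\Theta_qF\|_{H^s}\lesssim\|(1+{\cal A}_q)^{s/2}F\|_{L^2},\qquad\|\Theta_qF\|_{H^{-s}}\lesssim\|x_1^{-s}F\|_{L^2}.
\end{equation}
For the second bound write $\Theta_qF=Y_1^s\Theta_q((\ii qx_1)^{-s}F)$.

For $x>0$ we use the variables
\begin{equation}\label{var}
y:=(3x)^{1/3},\qquad h:=y^{-1/2},\qquad z:=h^{-1}\big(x_1-y,\ x_2+\tfrac12y^2,\ \zeta\big)\in\R^n .
\end{equation}
Substitution in \eqref{aj} gives
$$
a_1=h^{-2}+hz_1,\qquad a_2=h^{-1}z_1+hz_2+\tfrac12h^2z_1^2,\qquad a_3=h^{-1}z_2+\tfrac12z_1^2+h^2z_1z_2+\tfrac16h^3z_1^3,
$$
and therefore
\begin{equation}\label{Wexp}
W=h^{-4}+h^{-2}|z|^2+h^{-1}W_1(z)+W_2(z)+hW_3(h,z),\qquad W_1=2z_1+z_1^2z_2 .
\end{equation}
Here $W_2$ is a real polynomial, and each $(h\partial_h)^i\partial_z^\alpha W_3$ is bounded by a polynomial in $z$, uniformly for $h\leq1$. Note that $W_1$ is odd.

\section{Construction of the outgoing waves}\label{sec:wkb}

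In this section and the next one, $\e$ is absorbed in $V$. We put
$$
P:=\partial_{tt}-\Delta+m+V(\omega t,x),\qquad P_q:=\partial_{tt}+{\cal A}_q+m+V(\omega t,x),
$$
so that $P\Theta_q=\Theta_qP_q$.

\subsection{Hypotheses and symbols}
Let $V(\vartheta)=\sum_{j\in K}V_je^{\ii j\cdot\vartheta}$, $\vartheta\in\T^{\nu+1}$, be real, with $K\subset\Z^{\nu+1}$ finite. Let ${\cal G}$ be the group generated by $K$. We fix $j_*=(\ell_*,k_*)\in K$ with $k_*\neq0$ and set
$$
c:=-\frac{\omega\cdot\ell_*}{k_*},\qquad\beta:=1-c^2,\qquad\theta:=j_*\cdot\vartheta,\qquad V_*(\theta):=\sum_{i\in\Z}V_{ij_*}e^{\ii i\theta},
$$
$$
H(\kappa):=\beta k_*^2(-\ii\partial_\theta+\kappa)^2+V_*(\theta)\quad\text{on }L^2(\T),\qquad\kappa\in\R .
$$
Tori carry normalized measures. The hypotheses are the following.
\begin{itemize}
\item[(H1)] $0<c<1$.
\item[(H2)] $(\omega\cdot\ell+ck)/\sqrt\beta\notin\Z$ for all $(\ell,k)\in{\cal G}\setminus\Z j_*$.
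\item[(H3)] There is $\gamma\in(0,1]$ such that, for all $\kappa$, the lowest eigenvalue $\cE(\kappa)$ of $H(\kappa)$ is simple and at distance at least $\gamma$ from the rest of the spectrum.
\end{itemize}

\noindent{\it Uniformity.} We fix $K$, $j_*$, $q$, a bound for $|m|+\|V\|_{L^\infty}$, and a frequency $\bar\omega$ satisfying (H1), (H2). A statement involving an order $N$ is asserted for all $\omega$ in a neighbourhood of $\bar\omega$ which depends on $N$, and for all $m$, $V$ within the bound such that (H3) holds. \emph{The neighbourhood and all constants are independent of $\omega$, $m$, $V$, $\gamma$.}

\smallskip
Symbols are defined for $0<h\leq\gamma^2$, or a smaller range, and $\kappa\in\R$. A \emph{scalar symbol} $\sigma(h,\kappa)$ belongs to $S^p$ if $|(h\partial_h)^i\partial_\kappa^\alpha\sigma|\lesssim h^{p-\alpha/2}$ for all $i,\alpha$. An \emph{amplitude} is a series $b=\sum_jb_j(h,\kappa,z)e^{\ii j\cdot\vartheta}$, with $j$ in finitely many cosets of $\Z j_*$ in ${\cal G}$. It belongs to $S^p$ if
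$$
|(h\partial_h)^i\partial_\kappa^\alpha\partial_z^{\alpha'}b_j|\lesssim h^{p-\alpha/2}\langle z\rangle^{-L}\langle j+\kappa j_*\rangle^{-L}\qquad\forall i,\alpha,\alpha',L .
$$
We use the same notation for functions $\psi(h,\kappa,\theta)$, omitting $z$. The classes $S^p$ of amplitudes are preserved by $\partial_z$, by multiplication by $z$, $V$, $W_3$, and by the multipliers which act on the harmonic $j=(\ell,k)$ as
$$
\cD_t:=\omega\cdot(\ell+\kappa\ell_*),\qquad\cD_x:=k+\kappa k_*,\qquad\cD:=\cD_t+c\cD_x=\omega\cdot\ell+ck .
$$
The multiplier $\cD$ is constant on each coset of $\Z j_*$. On functions of $\theta$ one has $\cD=0$ and $\cD_x^2-\cD_t^2=\beta k_*^2(-\ii\partial_\theta+\kappa)^2$.

Since $\gamma^{-1}\leq h^{-1/2}$, Lemma \ref{lem:bloch} provides a normalized ground state $\psi_0(\kappa)$ of $H(\kappa)$ such that
\begin{equation}\label{bloch}
\cE\in S^0,\qquad\psi_0\in S^0,\qquad(H-\cE)^{-1}_\perp:S^p\to S^{p-1/2}.
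\end{equation}
Here $(H-\cE)^{-1}_\perp$ is the inverse on the orthogonal complement of $\psi_0$, extended by zero.

\subsection{The conjugated operator}
For $E\in\R$ and a scalar symbol $\sigma\in S^2$ we define
\begin{equation}\label{phase}
\begin{gathered}
\tau:=\tau_1y+\tau_0,\qquad\tau_1:=\frac q{\sqrt\beta},\qquad\tau_0:=\frac n{2\sqrt\beta},\qquad\kappa:=\frac{\tau-E}{ck_*},\\
\Phi:=E\Big(t-\frac xc\Big)+\int_{x_0}^x\Big(\frac{\beta\tau}c+\sigma(h,\kappa)\Big)dx .
\end{gathered}
\end{equation}
The point $x_0$ is chosen below. An amplitude becomes a function of $(t,x,X)$ through \eqref{var}, \eqref{phase} and $\vartheta=(\omega t,x)$. By the chain rule, the derivative in $x$ at fixed $(E,\vartheta,X)$ is
$$
\mathfrak d=h\partial_{z_2}-h^3\partial_{z_1}+\frac{\tau_1}{ck_*}h^4\partial_\kappa+\tfrac12h^6(z\cdot\partial_z-h\partial_h),\qquad\mathfrak d:S^p\to S^{p+1}.
$$
Since $\partial_t\Phi=\tau+\kappa\,\omega\cdot\ell_*$ and $\partial_x\Phi=k_*\kappa-c\tau+\sigma$, we have
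\begin{equation}\label{deriv}
-\ii\partial_t(e^{\ii\Phi}b)=e^{\ii\Phi}(\tau+\cD_t)b,\qquad-\ii\partial_x(e^{\ii\Phi}b)=e^{\ii\Phi}{\cal K}b,\qquad{\cal K}:=-c\tau+{\cal Q},
\end{equation}
with ${\cal Q}:=\sigma+\cD_x-\ii\mathfrak d$. Hence $h^2P_q(e^{\ii\Phi}b)=e^{\ii\Phi}\cP[\sigma]b$, where
\begin{align}
h^{-2}\cP[\sigma]&={\cal K}^2-(\tau+\cD_t)^2-h^{-2}\Delta_z+q^2W+m+V\label{Psig}\\
&=-\beta\tau^2-2\tau\cD-2c\tau\sigma+2\ii c\tau\mathfrak d+\ii c\tau_1h^4+{\cal Q}^2-\cD_t^2-h^{-2}\Delta_z+q^2W+m+V.\nonumber
\end{align}
We insert \eqref{Wexp} and $\beta\tau^2=q^2h^{-4}+qnh^{-2}+\beta\tau_0^2$. This gives
\begin{equation}\label{Pexp}
\cP[\sigma]=\cP_0+h\cP_1+h^2\cP_2-2c\tau_1\sigma+\cP_3[\sigma],
\end{equation}
\begin{gather*}
\cP_0:=-\Delta_z+q^2|z|^2-qn-2\tau_1\cD,\qquad\cP_1:=2\ii c\tau_1\partial_{z_2}+q^2W_1,\\
\cP_2:=\cD_x^2-\cD_t^2+V-2\tau_0\cD+q^2W_2+m-\beta\tau_0^2 .
\end{gather*}
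The remainder satisfies
\begin{equation}\label{P3}
\cP_3[\sigma]:S^p\to S^{p+3},\qquad\cP_3[\sigma+\sigma']-\cP_3[\sigma]:S^p\to S^{p+p'+2}\quad\text{if }\sigma'\in S^{p'},\ p'\geq2 .
\end{equation}

Let $G$ be the $L^2$-normalized multiple of $e^{-q|z|^2/2}$, and let $\Pi$ be the orthogonal projector onto the functions $G(z)\psi(\theta)$. On the harmonic $(\ell,k)$ the eigenvalues of $\cP_0$ are
$$
2q\big(i-(\omega\cdot\ell+ck)/\sqrt\beta\big),\qquad i=0,1,2,\dots
$$
By (H2), $\cP_0$ has a partial inverse $\cR$ with $\cP_0\cR=1-\Pi$. On each coset $\cR$ is a resolvent, or the reduced resolvent, of the harmonic oscillator. It is continuous on the Schwartz space and independent of $(h,\kappa)$, so it preserves $S^p$. At a given order only finitely many cosets occur below, determined by $K$ and the order. On these, $\cR$ exists and is uniformly bounded for $\omega$ near $\bar\omega$. This is the only use of (H2).

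The operator $\cP_1$ reverses the parity in $z$, and does not act on $\vartheta$. Hence
\begin{equation}\label{eff}
\Pi\cP_1\Pi=0,\qquad\Pi(\cP_2-\cP_1\cR\cP_1)G\psi=G\,(H(\kappa)+C_0)\psi
\end{equation}
for a constant $C_0$. Put $\sigma_0:=h^2(\cE+C_0)/(2c\tau_1)\in S^2$ and
$$
{\cal T}\psi:=\big[1-h\cR\cP_1-h^2\cR(\cP_2-\cP_1\cR\cP_1-\cE-C_0)\big]G\psi .
$$
Collecting the terms of order $1$, $h$, $h^2$ in \eqref{Pexp} and using \eqref{eff}, we obtain
\begin{equation}\label{intertw}
\cP[\sigma_0]\,{\cal T}\psi-h^2G\,(H-\cE)\psi\in S^{p+3}\qquad\forall\psi\in S^p .
\end{equation}

\subsection{The iteration}
\begin{lemma}\label{lem:iter}
For every $p\in\{3,\frac72,4,\dots\}$ there are a complex symbol $\sigma\in\sigma_0+S^3$ and an amplitude $b\in G\psi_0+S^{1/2}$ such that $\cP[\sigma]b\in S^p$.
\end{lemma}
\begin{proof}
For $p=3$ take $\sigma=\sigma_0$, $b={\cal T}\psi_0$, and use \eqref{intertw}. Suppose that $r:=\cP[\sigma]b\in S^p$, and write $\Pi r=G\phi$. Define
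$$
\sigma':=\frac{\langle\phi,\psi_0\rangle}{2c\tau_1}\in S^p,\qquad\psi:=-h^{-2}(H-\cE)^{-1}_\perp\phi\in S^{p-5/2},\qquad b':=-\cR r+{\cal T}\psi .
$$
Then $b'\in S^{p-5/2}\subset S^{1/2}$. By \eqref{Pexp}, \eqref{P3}, \eqref{intertw} and $\sigma-\sigma_0\in S^3$, the following identities hold modulo $S^{p+1/2}$:
\begin{align*}
\cP[\sigma](b-\cR r)&\equiv r-(1-\Pi)r=G\phi,\\
\cP[\sigma]\,{\cal T}\psi&\equiv-G\phi+\langle\phi,\psi_0\rangle G\psi_0,\\
(\cP[\sigma+\sigma']-\cP[\sigma])(b+b')&\equiv-\langle\phi,\psi_0\rangle G\psi_0 .
\end{align*}
Their sum shows that $\cP[\sigma+\sigma'](b+b')\in S^{p+1/2}$.
\end{proof}

It remains to identify the imaginary part of the phase. For a real $\sigma$ and an amplitude $b$ we write
$$
\cI_E[b]:=h^{1-n/2}e^{\ii\Phi}b .
$$
Since $dX=h^ndz$, its norm in $L^2_X$ is $O(h^{1+p})$ when $b\in S^p$. We fix a real $\varrho\in{\cal C}^\infty(\R)$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

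\begin{proposition}[Outgoing waves]\label{prop:wkb}
For every $N$ there is $C_N$ such that, with $x_0:=C_N\gamma^{-12}$, the following holds. There are a real symbol $\sigma\in S^2$ and amplitudes $b,r_0\in S^0$, $r\in S^N$, supported in $\{x\geq x_0,\ |hz|\leq1\}$, such that
$$
P_q\,\cI_E[b]=\cI_E[r+r_0]\qquad\forall E\in\R .
$$
In the region $x\geq2x_0$ one has $r_0=0$ and $b-G\psi_0\in S^{1/2}$.
\end{proposition}
\begin{proof}
The condition $h\leq\gamma^2$ means $3x\geq\gamma^{-12}$. Take $\sigma$, $b$ from Lemma \ref{lem:iter} with $p\geq N+2$. Fix $E$, regard amplitudes as functions of $(x,\vartheta,X)$, and let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(d\vartheta\,dX)$, linear in the first entry. From the definition of ${\cal K}$,
$$
\langle{\cal K}b',b\rangle-\langle b',{\cal K}b\rangle=\ii(2\Im\sigma-\partial_x)\langle b',b\rangle .
$$
Take $b'={\cal K}b$. All terms of \eqref{Psig} other than ${\cal K}^2$ are symmetric at each $x$, so
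$$
h^{-2}\Im\langle\cP[\sigma]b,b\rangle=(2\Im\sigma-\partial_x)J,\qquad J:=\Re\langle{\cal K}b,b\rangle=-c\tau_1h^{n-2}(1+\iota),
$$
with $\iota\in S^{1/2}$. For $C_N$ large, $|\iota|\leq\frac12$ and $h\le\frac12$ on $x\geq x_0$. Since $E$ is arbitrary, it follows that $\Im\sigma-\partial_xJ/(2J)\in S^p$.

Thus $\tilde\sigma:=\Re\sigma+\ii\partial_xJ/(2J)$ also satisfies $\cP[\tilde\sigma]b\in S^p$. Moreover $\exp(\ii\int\tilde\sigma)$ is a multiple, independent of $x$, of
$$
h^{1-n/2}(1+\iota)^{-1/2}\exp\Big(\ii\int\Re\sigma\Big).
$$
Hence the symbol $\Re\sigma$ and the amplitude $(1+\iota)^{-1/2}b$ solve the equation on $x\geq x_0$, with a remainder in $S^N$.

Finally multiply the amplitude by $\varrho(2h^2|z|^2)\,(1-\varrho(x/x_0))$. The first factor changes it by an element of $\bigcap_pS^p$, because of the decay in $z$. The second is a scalar symbol in $S^0$, since $x\partial_x=-\frac16h\partial_h$. Its commutator with $P_q$ produces $r_0$.
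\end{proof}

We record how derivatives act. Let $a\in S^p$ be supported in $\{x\geq x_0,\ |hz|\leq1\}$. By \eqref{deriv}, \eqref{Wexp} and $x_1=h^{-2}+hz_1$,
\begin{equation}\label{act}
\begin{gathered}
\partial_t\cI_E[a]\in\cI_E[S^{p-2}],\qquad(\partial_x+\ii c\tau)\cI_E[a]\in\cI_E[S^p],\\
{\cal A}_q\cI_E[a]\in\cI_E[S^{p-4}],\qquad x_1^{-1}\cI_E[a]\in\cI_E[S^{p+2}].
\end{gathered}
\end{equation}
The new amplitudes do not depend on $E$, and their supports are contained in that of $a$.

\section{Wave packets}\label{sec:packets}

\begin{proposition}\label{prop:packet}
For every $N$ there are $t_*\lesssim\gamma^{-12}$ and a smooth function $u$ on $[t_*,\infty)\times\cM$, with $u(t)$ in the range of $\Theta_1$, such that for all $t,T\geq t_*$ and $s\in\R$
\begin{gather}
\|Pu(t)\|_{H^N}\lesssim t^{-N},\qquad\|u[t]\|_s\lesssim_st^{(s+1)/3},\label{pk1}\\
\frac1T\int_T^{4T}\|u[t]\|_s^2\,dt\lesssim_sT^{(2s-1)/3},\qquad\frac1T\int_T^{4T}\|u(t)\|_{L^2}^2\,dt\gtrsim T^{-1/3}.\label{pk2}
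\end{gather}
\end{proposition}
\begin{proof}
Apply Proposition \ref{prop:wkb} with $q=1$ and an order $N'\geq8N+2$. Fix a nonzero $\chi\in{\cal C}_c^\infty(\R)$ supported in an interval of length $|\bar\omega\cdot\ell_*|/2$. Set
$$
\cJ[a]:=\int\chi(E)\,\cI_E[a]\,dE,\qquad u:=\Theta_1\cJ[b].
$$

{\sc Bounds at fixed $x$.} We claim that, for $a\in S^p$ and every $L$,
\begin{align}
\|\cJ[a](t,x,\cdot)\|_{L^2_X}&\lesssim h^{1+p}\big(1+x^{-3/4}|t-x/c|\big)^{-L},\label{J1}\\
\|\cJ[a](\cdot,x,\cdot)\|_{L^2_{t,X}}&\lesssim h^{1+p}.\label{J2}
\end{align}
On symbols $\partial_E=-(ck_*)^{-1}\partial_\kappa$, which costs a factor $h^{-1/2}\simeq x^{1/12}$. In particular
$$
\Big|\partial_E^\alpha\int_{x_0}^x\sigma\,dx\Big|\lesssim x^{2/3+\alpha/12}\leq x^{3\alpha/4},\qquad\alpha\geq1 .
$$
Integration by parts against $e^{\ii E(t-x/c)}$ gives \eqref{J1}.

By Plancherel's theorem in $t$, the contribution of the harmonic $j$ to $\cJ[a]$ has squared norm $2\pi h^2\int|\chi|^2\|a_j\|_{L^2_z}^2dE$. At fixed $x$, $\kappa$ varies in an interval of bounded length. So we can sum the norms over $j$, and \eqref{J2} follows.

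For $a=G\psi_0$ only the harmonics $ij_*$ occur. Their time frequencies lie in the disjoint sets ${\rm supp}\,\chi+i\,\omega\cdot\ell_*$. They are therefore orthogonal, and the squared norm equals $2\pi h^2\|\chi\|_{L^2}^2$. Applying \eqref{J2} to $b-G\psi_0$, we get
\begin{equation}\label{J3}
\|\cJ[b](\cdot,x,\cdot)\|_{L^2_{t,X}}\gtrsim h\qquad\text{for }x\geq Cx_0 .
\end{equation}

{\sc Integration in $x$.} By \eqref{J1}, the region $x\notin[ct/2,2ct]$ contributes $O(t^{-L})$ to $\|\cJ[a](t)\|_{L^2}$, for every $L$. In the remaining region $h\simeq t^{-1/6}$. Hence \eqref{J1} and \eqref{J2} give, respectively,
$$
\|\cJ[a](t)\|_{L^2}^2\lesssim t^{(2-p)/3},\qquad\int_T^{4T}\|\cJ[a](t)\|_{L^2}^2dt\lesssim T^{(2-p)/3}.
$$
If $s$ is an even integer, \eqref{sob} and \eqref{act} bound $\|\Theta_1\cJ[a]\|_{H^s}$ by $\|\cJ[a']\|_{L^2}$ with $a'\in S^{p-2s}$. So the last two estimates hold for $\|\Theta_1\cJ[a]\|_{H^s}$ with $p-2s$ in place of $p$. By interpolation this is true for all real $s$.

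This proves the upper bounds for $u$ and $\partial_tu$, and the bound for the term $\Theta_1\cJ[r]$ of $Pu$. The term $\Theta_1\cJ[r_0]$ is $O(t^{-L})$ in every $H^s$ once $ct>4x_0$. For the lower bound, integrate the square of \eqref{J3} over $x\in[2cT,3cT]$. By \eqref{J1}, the times $t\notin[T,4T]$ contribute $O(T^{-L})$. We take for $t_*$ a large multiple of $x_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:growth} and Corollary \ref{cor}}\label{sec:p1}

{\sc Verification of the hypotheses.} We use the potential $\e V$ and $\bar\omega=\omega$. In case $(i)$ take $j_*=(-1,k)$ and $K=\{\pm j_*\}$. Then $c=\omega/k$, (H2) is void, and (H3) is Lemma \ref{lem:gap}-$(i)$.

In case $(ii)$ we have $0<|c|<1$, and we may assume $c>0$ after replacing $x$ by $-x$. For small $\e\neq0$, (H3) follows from Lemma \ref{lem:gap}-$(ii)$. If $(\ell,k)\notin\Z j_*$, then $\ell-k\ell_*/k_*\neq0$, because $j_*$ is primitive. Hence, for each $i\in\Z$, the analytic function
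$$
\omega\mapsto\omega\cdot(\ell-k\ell_*/k_*)-i\sqrt{1-(\omega\cdot\ell_*/k_*)^2},\qquad|\omega\cdot\ell_*|<|k_*|,
$$
does not vanish identically. So (H2) holds outside a null set.

\smallskip
Let $\cU(t,t')$ be the propagator of \eqref{lin}, and let
$$
{\cal W}(v,u):=\int_\cM(\partial_tv\,\bar u-v\,\partial_t\bar u).
$$
This form puts $\cH^s$ and $\cH^{1-s}$ in duality. If $Pv=0$, then $\frac d{dt}{\cal W}(v,u)=-\langle v,Pu\rangle$. In particular $\cU$ preserves ${\cal W}$, so $\cU(t,0)$ and its inverse have the same norm on $\cH^{1/2}$.

\begin{lemma}\label{lem:dich}
Either $\|v[t]\|_{1/2}$ is not polynomially bounded on $\R_+$ for a residual set of smooth real data, or there is $L$ such that $\|\cU(t,t')\|_{\cH^{1/2}\to\cH^{1/2}}\lesssim\langle t\rangle^L$ for $0\leq t'\leq t$.
\end{lemma}
\begin{proof}
For each integer $l$, the smooth data with $\|v[t]\|_{1/2}\leq l\langle t\rangle^l$ on $\R_+$ form a closed, convex, symmetric set. If the first alternative fails, one of these sets contains a neighbourhood of $0$. Then $\|\cU(t,0)\|_{\cH^l\to\cH^{1/2}}\lesssim\langle t\rangle^l$ for some integer $l\geq1$.

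For $T\geq1$ let $Q:=\sup_{0\leq t\leq T}\|\cU(t,0)\|$, the norm being taken on $\cH^{1/2}$. Then $\|\cU(t,t')\|\leq Q^2$ for $t,t'\in[0,T]$. Let $\cU_0$ be the flow of $\partial_{tt}-\Delta+1$, which is bounded on every $\cH^s$. The operator $B(t)(v,v'):=(0,(1-m-\e V)v)$ maps $\cH^s$ to $\cH^{s+1}$. Put $D_0:=\cU_0$ and $D_i(t):=\int_0^t\cU_0(t-t')B(t')D_{i-1}(t')dt'$. Then $\|D_i(t)\|_{\cH^s\to\cH^{s+i}}\lesssim T^i$, and
$$
\cU(t,0)=\sum_{i<4l}D_i(t)+\int_0^t\cU(t,t')B(t')D_{4l-1}(t')\,dt' .
$$
We use this formula for the part of the data with $\sqrt{1-\Delta}>R$, and the bound from $\cH^l$ for the rest. This gives
$$
Q\lesssim T^lR^l+T^{4l}(1+Q^2R^{-4l})\qquad\forall R\geq1 .
$$
The choice $R=Q^{1/(2l)}$ yields $Q\lesssim T^lQ^{1/2}+T^{4l}$, hence $Q\lesssim T^{4l}$. We take $L=8l$.
\end{proof}

The first alternative implies \eqref{growth}. Assume the second one, and take $u$ from Proposition \ref{prop:packet} with $N=L+3$. For every solution $v$ the limit
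$$
{\cal W}_\infty(v):=\lim_{t\to+\infty}{\cal W}(v,u)
$$
exists, and it is a continuous linear functional of the smooth initial data.

This functional is not zero. Indeed, by \eqref{pk2} there are arbitrarily large $T$ with $\|u(T)\|_{L^2}\geq T^{-1}$. The smooth solution with $v[T]=(0,u(T)/\|u(T)\|_{L^2}^2)$ satisfies
$$
|{\cal W}_\infty(v)-1|\lesssim T\int_T^\infty t^{L-N}dt\lesssim T^{-1}.
$$
So ${\cal W}_\infty$ does not vanish on $\Re v$ or on $\Im v$. The real data with ${\cal W}_\infty\neq0$ therefore form an open dense set.

For such data, $\|v[t]\|_s\|u[t]\|_{1-s}\gtrsim1$ for large $t$. By \eqref{pk2}, every interval $[T,4T]$ with $T\geq t_*$ contains a time at which $\|u[t]\|_{1-s}\lesssim t^{(1-2s)/6}$. This proves \eqref{growth}. Corollary \ref{cor} follows, since such a conjugation would make all solutions bounded in $\cH^s$. \qed

\section{Proof of Theorem \ref{thm:forced}}\label{sec:p2}

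In this section function spaces are taken on $\T\times\cM$, and $\|\cdot\|$ is the $L^2$ norm. For ${\sf p}=(m,\e,\omega)$ in $\R\times(\R\setminus\{0\})\times(0,k)$ let
$$
L_{\sf p}:=\omega^2\partial_\vphi^2-\Delta+m+\e\cos(kx-\vphi).
$$
Suppose that \eqref{forced} has a solution in $L^\infty(\R_+,L^2(\cM))$. As in Massera \cite{Mas}, the averages of its translates by multiples of $2\pi/\omega$ have a weak-$*$ limit point, which is a periodic solution. Dividing by $\e$, we get $g\in L_{\sf p}(L^2)$. It thus suffices to prove that, for every compact set ${\sf K}$ of parameters and every $A>0$, the set
$$
{\cal Y}:=\big\{g\in{\cal C}^\infty(\T\times\cM,\R):\ g=L_{\sf p}v\ \text{ for some }{\sf p}\in{\sf K},\ \|v\|\leq A\big\}
$$
is nowhere dense. It is closed, by weak compactness.

\subsection{The flux obstruction}
\begin{lemma}\label{lem:flux}
Fix $s'\geq0$ and $A'>0$. For each ${\sf p}\in{\sf K}$ there is a complex subspace $F_{\sf p}\subset H^{s'}$ of dimension $19$ with the following property. If $\delta>0$ is small and
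$$
f\in F_{\sf p},\qquad f=L_{\sf p}v+\rho,\qquad v\in H^2,\qquad\|v\|\leq A',\qquad\|\rho\|\leq A'\delta,
$$
then $\|f\|_{H^{s'}}\lesssim\delta^{1/2}$. The constants are uniform in ${\sf p}\in{\sf K}$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:wkb} with $j_*=(-1,k)$, $E=0$ and $q=1,\dots,19$. By Lemma \ref{lem:gap}-$(i)$ and a finite covering of ${\sf K}$, all bounds are uniform. The functions $\cI_0[a]$ depend on $t$ only through $\vphi=\omega t$. Put $\varrho_R(x):=\varrho(x/R)$ and
$$
f_q:=\Theta_q\cI_0[r+r_0],\qquad w_q:=\Theta_q(\varrho_R\cI_0[b]).
$$
If $N$ is large, $f_q$ is bounded in $H^{s'}$, by \eqref{sob} and \eqref{act}. For $R\geq2x_0$ we have $L_{\sf p}w_q=f_q+e_q$, where
$$
e_q=\Theta_q\big((\varrho_R-1)\cI_0[r]-2\varrho_R'\partial_x\cI_0[b]-\varrho_R''\cI_0[b]\big).
$$
At fixed $x$, in $L^2(d\vphi\,dX)$, Parseval's identity and \eqref{act} give
$$
\|\cI_0[b]\|\lesssim h,\qquad\|\partial_x\cI_0[b]\|\lesssim h^{-1},\qquad\Im\langle\partial_x\cI_0[b],\cI_0[b]\rangle=-c\tau_1+O(h^{1/2}),
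$$
the last for $x\geq 2x_0$. Since $h\simeq x^{-1/6}$, we get $\|w_q\|\lesssim R^{1/3}$ and $\|e_q\|\lesssim R^{-1/3}$. Moreover $\langle L_{\sf p}w_q,w_q\rangle$ is real. Therefore, as $R\to\infty$,
$$
\Im\langle f_q,w_q\rangle=-\Im\langle e_q,w_q\rangle=\int(\varrho_R^2)'\,\Im\langle\partial_x\cI_0[b],\cI_0[b]\rangle\,dx+o(1)=\frac{cq}{\sqrt\beta}+o(1).
$$
In particular the mutually orthogonal functions $f_q$ are nonzero. Let $F_{\sf p}$ be their span.

For $f=\sum\alpha_qf_q$ put $w:=\sum\alpha_qw_q$ and $e:=\sum\alpha_qe_q$. By orthogonality, $\Im\langle f,w\rangle\gtrsim|\alpha|^2$ for large $R$. On the other hand, if $f=L_{\sf p}v+\rho$, then
$$
\langle f,w\rangle=\langle v,f+e\rangle+\langle\rho,w\rangle=\langle v,L_{\sf p}v\rangle+\langle v,\rho\rangle+\langle v,e\rangle+\langle\rho,w\rangle ,
$$
and the first term on the right is real. Thus $|\alpha|^2\lesssim\delta+|\alpha|(R^{-1/3}+\delta R^{1/3})$. Taking $R=\delta^{-3/2}$ gives $|\alpha|\lesssim\delta^{1/2}$.
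\end{proof}

\subsection{Measure estimates}
Suppose that ${\cal Y}$ has an interior point. By density and weak compactness, there are $s\geq1$ and an open ball ${\cal B}$ of the real space $H^s$ such that every $g\in{\cal B}$ equals $L_{{\sf p}'}v$ for some ${\sf p}'\in{\sf K}$ and $\|v\|\leq A$.

Take a $\delta^3$-net of ${\sf K}$ with $O(\delta^{-9})$ points. Let ${\sf A}:=-\partial_\vphi^2-\Delta$ and $\Pi_\delta:=(1+\delta^2{\sf A})^{-1}$. For smooth $V$, the commutator $[V,\Pi_\delta]=\delta^2\Pi_\delta[{\sf A},V]\Pi_\delta$ is $O(\delta)$ on $L^2$. Also $\|\Pi_\delta g-g\|\lesssim\delta$ for $g\in{\cal B}$, and $(L_{\sf p}-L_{{\sf p}'})\Pi_\delta=O(\delta)$ if $|{\sf p}-{\sf p}'|\leq\delta^3$. Replacing $v$ by $\Pi_\delta v$, we see that ${\cal B}$ is covered by the open sets
$$
{\cal O}_{\sf p}:=\big\{g\in H^s:\ \|g-L_{\sf p}v\|<C\delta\ \text{ for some }v\in H^2,\ \|v\|\leq A\big\},
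$$
where ${\sf p}$ runs through the net.

Fix $s'>s+(d+1)/2$. The inclusion $H^{s'}\subset H^s$ is Hilbert-Schmidt with dense range. Let ${\mathbb P}$ be the centred Gaussian measure on real $H^s$ with Cameron-Martin space $H^{s'}$. Then ${\mathbb P}({\cal B})>0$. The measure ${\mathbb P}\otimes{\mathbb P}$ on complex $H^s$ is the law of $Z+Z'$, where $Z$ is a standard Gaussian vector in $(F_{\sf p},\|\cdot\|_{H^{s'}})\simeq\R^{38}$ and $Z'$ is independent of $Z$.

By Lemma \ref{lem:flux}, the set ${\cal O}_{\sf p}+\ii{\cal O}_{\sf p}$ meets every translate of $F_{\sf p}$ in a set of diameter $O(\delta^{1/2})$. Conditioning on $Z'$, we obtain ${\mathbb P}({\cal O}_{\sf p})^2\lesssim\delta^{19}$. Hence
$$
0<{\mathbb P}({\cal B})\lesssim\delta^{-9}\,\delta^{19/2},
$$
which is false for small $\delta$. \qed

\section{Proof of Theorem \ref{thm:nonlin}}\label{sec:p3}

Here $\cM=\cN$. Let $\Lambda:=\sqrt{-\Delta+m}$ and $\lambda_k:=\sqrt{k^2+m}$. We assume that
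\begin{equation}\label{indep}
\text{the distinct eigenvalues of $\Lambda$ are linearly independent over }\mathbb Q .
\end{equation}
This excludes countably many $m>0$. Indeed a nontrivial finite combination of functions $\sqrt{\mu_i+m}$, with distinct $\mu_i\geq0$, is analytic in $m>0$, and it is not identically zero because the branch points differ. We fix $s\geq50$ and an integer $N$, large in terms of $s$, and put $T:=\e^{-32}$.

\subsection{The background}
There are a real-valued polynomial ${\sf U}=Z_0+\bar Z_0+Z_1+\bar Z_1+O(|Z|^3)$ in $(Z,\bar Z)$, $Z\in\C^2$, and real polynomials $\omega_i=\lambda_i+O(|Z|^2)$ in $(|Z_0|^2,|Z_1|^2)$, $i=0,1$, such that
$$
U_Z(t,x):={\sf U}\big(Z_0e^{\ii\omega_0t},\,Z_1e^{\ii(\omega_1t-x)}\big)
$$
solves \eqref{nlkg} up to a polynomial in the same arguments which vanishes to order $N+1$.

This is the Lindstedt construction. On the monomial $Z^\alpha\bar Z^{\alpha'}$, with $\ell=(\ell_0,\ell_1):=\alpha-\alpha'$, the operator $\partial_{tt}-\partial_x^2+m$ acts as $\lambda_{\ell_1}^2-(\omega\cdot\ell)^2$. At $\bar\omega:=(\lambda_0,\lambda_1)$ this vanishes only for $\ell=\pm(1,0),\pm(0,1)$, by \eqref{indep}. One proceeds by induction on the degree, keeping all coefficients real. The monomials $Z_i|Z_0|^{2a}|Z_1|^{2b}$ of the error and their conjugates are removed by a real correction of $\omega_i$. All the others are removed by a correction of ${\sf U}$.

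Let $U:=U_{(\e,\e)}$, and let $P:=\partial_{tt}-\Delta+m+3U^2$ be the linearized operator. Its potential is $V(\omega t,x)$, where $V=O(\e^2)$ has a fixed finite set of harmonics, all of the form $(\ell_0,\ell_1,-\ell_1)$. We take $j_*=(1,-1,1)$, so that $c=\omega_1-\omega_0$. At $\bar\omega$ we have
$$
c=\frac1{\lambda_0+\lambda_1}\in(0,1),\qquad\beta=2\lambda_0(\lambda_1-\lambda_0),\qquad\bar\omega\cdot\ell-c\,\ell_1=(\ell_0+\ell_1)\lambda_0 .
$$
The number $\lambda_0^2/\beta$ is irrational by \eqref{indep}, and $\ell_0+\ell_1=0$ only on $\Z j_*$. So $\bar\omega$ satisfies (H1) and (H2). Since $V_{j_*}=6\e^2+O(\e^4)$, Lemma \ref{lem:gap}-$(ii)$ gives (H3) with $\gamma=\e^2$. For small $\e$, Proposition \ref{prop:packet} therefore provides a wave packet $u$, with $t_*\lesssim\e^{-24}$ and constants independent of $\e$.

\subsection{The linearized flow}
\begin{lemma}\label{lem:linflow}
For $|t-t'|\leq T$ the propagator of $P$ satisfies $\|\cU(t,t')\|_{\cH^{9/2}\to\cH^{9/2}}\lesssim T^5$.
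\end{lemma}
\begin{proof}
By Duhamel's formula with respect to the free flow, a solution satisfies $\|v[t]\|_{r+1}\lesssim\|v[t']\|_{r+1}+T\sup\|v\|_{H^r}$. So it suffices to prove the bound $O(T)$ on $\cH^{1/2}$.

In the variables $w_\pm:=\Lambda^{1/2}v\mp\ii\Lambda^{-1/2}\partial_tv$ the equation reads
\begin{equation}\label{wsys}
\partial_tw=\ii{\sf J}\big(\Lambda+B(\omega t)\big)w,\qquad{\sf J}:=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad B:=\tfrac12\Lambda^{-1/2}V\Lambda^{-1/2}\begin{pmatrix}1&1\\1&1\end{pmatrix},
\end{equation}
on ${\cal X}:=L^2(\cN)^2$. It conserves $\langle{\sf J}w,w\rangle$. Split ${\cal X}={\cal X}_0\oplus{\cal X}_+\oplus{\cal X}_-$, where ${\cal X}_0$ is spanned by $(1,0)$, $(e^{-\ii x},0)$, $(0,1)$, $(0,e^{\ii x})$, and ${\cal X}_\pm:={\cal X}_0^\perp\cap\ker({\sf J}\mp1)$.

{\sc Block-decoupling.} Consider the trigonometric polynomials $R(\vphi)=\sum R_\ell e^{\ii\ell\cdot\vphi}$ whose coefficients are bounded operators on ${\cal X}$, preserve $(L^2_\perp)^2$, and map $e^{\ii k'x}\C^2$ to $e^{\ii(k'-\ell_1)x}\C^2$ for all $k'$. They form an algebra $\mathfrak A$, which contains ${\sf J}B$ and the three projectors. Let $R^{\rm off}$ be the off-diagonal part of $R$ with respect to the splitting. The divisors of the homological equation
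\begin{equation}\label{hom}
\omega\cdot\partial_\vphi F-[\ii{\sf J}\Lambda,F]=R^{\rm off},\qquad R\in\mathfrak A,
\end{equation}
are $\omega\cdot\ell-\varsigma\lambda+\varsigma'\lambda'$, where $\varsigma,\varsigma'$ are signs and $\lambda,\lambda'$ are eigenvalues of $\Lambda$. We check that those which occur do not vanish at $\bar\omega$.

On $(L^2_\perp)^2$ we have $\varsigma=-\varsigma'$, and $\lambda,\lambda'>\lambda_1$ by Lemma \ref{lem:spec}, so \eqref{indep} applies. On the functions of $x$, a vanishing divisor means
$$
\varsigma\lambda_k-\varsigma'\lambda_{k'}=\ell_0\lambda_0+\ell_1\lambda_1,\qquad k=k'-\ell_1 .
$$
If $|k|\geq2$ or $|k'|\geq2$, then \eqref{indep} forces $|k|=|k'|$ and $\varsigma=\varsigma'$. Otherwise it gives $\ell_1=\varsigma|k|-\varsigma'|k'|$, that is $k+\varsigma|k|=k'+\varsigma'|k'|$. For $|k|\leq1$ this quantity is $0$ on ${\cal X}_0$ and $\pm2$ on ${\cal X}_\pm$. In both cases the two modes lie in the same block.

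Since $\Lambda$ has discrete spectrum, for each $\ell$ these divisors tend to infinity with $\lambda+\lambda'$. For finitely many $\ell$ and small $\e$, their moduli are thus bounded below by some $\delta_0>0$. Choose ${\sf k}\in L^1(\R)$ with $\int{\sf k}(t)e^{\ii t\xi}dt=1/(\ii\xi)$ for $|\xi|\geq\delta_0$. As in \cite{BDM}, the formula
$$
F_\ell:=\int{\sf k}(t)\,e^{\ii t\omega\cdot\ell}e^{-\ii t{\sf J}\Lambda}R_\ell^{\rm off}e^{\ii t{\sf J}\Lambda}\,dt
$$
gives a solution $F\in\mathfrak A$ of \eqref{hom} with $\|F_\ell\|\lesssim\|R^{\rm off}_\ell\|$.

The change of variables $1+F$ replaces the vector field $\ii{\sf J}\Lambda+R$ by
$$
\ii{\sf J}\Lambda+(1+F)^{-1}(R-R^{\rm off}+RF).
$$
As $R=O(\e^2)$, the bound for the off-diagonal part gains a factor $\e^2$. We repeat this finitely many times, truncating the Neumann series at order $\e^N$. We obtain $\Psi(\vphi)=1+O(\e^2)$ which conjugates \eqref{wsys} to a block-diagonal system, up to a bounded operator of norm $O(\e^N)$.

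{\sc Approximate solutions.} Let $w'$ solve the block-diagonal system with datum in ${\cal X}_\pm$ at time $t'$. Then $w:=\Psi(\omega t)w'$ solves \eqref{wsys} with error $O(\e^N\|w'\|)$. Hence
$$
\pm\langle{\sf J}w,w\rangle\simeq\|w'\|^2,\qquad\Big|\frac d{dt}\langle{\sf J}w,w\rangle\Big|\lesssim\e^N\|w'\|^2 ,
$$
and $\|w(t)\|\lesssim\|w(t')\|$ for $|t-t'|\leq T$.

Next write $U(t)=U_{Z'}(t-t')$ with $|Z_i'|=\e$. The four derivatives of $U_{Z'}(t-t')$ with respect to $Z_i'$, $\bar Z_i'$ have size $O(T)$ and solve the linearized equation with error $O(\e^NT)$. At time $t'$ they are $O(\e^2)$-close to a fixed basis of ${\cal X}_0$.

Every datum at time $t'$ is a bounded combination of the data of these approximate solutions. We obtain an approximate propagator, equal to the identity at $t'$, with norm $O(T)$ and error $O(\e^NT)$. By Duhamel's formula, $Q:=\sup_{|t-t'|\leq T}\|\cU(t,t')\|$ satisfies $Q\lesssim T+\e^NT^2Q$. Hence $Q\lesssim T$.
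\end{proof}

\subsection{Conclusion}
Let $t_0:=\e^{-25}$, which exceeds $t_*$ for small $\e$. By \eqref{pk2} there is $t_1\in[\e^{-31},4\e^{-31}]$ with $\|u(t_1)\|_{L^2}\gtrsim t_1^{-1/6}$. Put
$$
\delta:=\e\,t_0^{-(s+1)/3}\leq\e^{426}\leq T^{-13}.
$$
Let $v$ be the solution of \eqref{nlkg} of the form
$$
v=U+\tilde v,\qquad\tilde v=\delta(u+\bar u)+\rho,\qquad\rho[t_0]=0 .
$$
By \eqref{pk1}, $\|v[t_0]\|_s\lesssim\e$. The remainder solves
$$
P\rho=O(\e^N)-\delta(Pu+\overline{Pu})-3U\tilde v^2-\tilde v^3 .
$$
The space $H^{9/2}(\cN)$ is an algebra contained in $L^\infty$. As long as $t\leq t_1$ and $\|\rho[t]\|_{9/2}\leq\delta$, \eqref{pk1} gives $\|\tilde v\|_{H^{9/2}}\lesssim\delta T^2$. Then, by Lemma \ref{lem:linflow} and for $N$ large,
$$
\|\rho[t]\|_{9/2}\lesssim T^6\big(\e^N+\delta t_0^{-N}+\delta^2T^4\big)\lesssim\delta T^{-3}.
$$
By continuity the solution exists on $[t_0,t_1]$ and satisfies this bound there. It stays smooth, since it is bounded in $L^\infty$.

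The function $u(t_1)$ is orthogonal to $U(t_1)$ and to $\bar u(t_1)$. Hence
$$
|\langle v(t_1),u(t_1)\rangle|\geq\delta\|u(t_1)\|_{L^2}^2-C\delta T^{-3}\|u(t_1)\|_{L^2}\gtrsim\delta\,t_1^{-1/3}.
$$
By \eqref{pk1}, $\|u(t_1)\|_{H^{-s}}\lesssim t_1^{(1-s)/3}$. We conclude that
$$
\|v(t_1)\|_{H^s}\gtrsim\delta\,t_1^{(s-2)/3}\gtrsim\e^{30-2s}\geq\e^{-s-20}.
$$
Translating time by $t_0$ and replacing $\e$ by a small fixed multiple of $\e$ proves the theorem. \qed

\section{Appendix}

Let $H(\kappa)={\sf b}(-\ii\partial_\theta+\kappa)^2+V_*(\theta)$ on $L^2(\T)$. We assume that ${\sf b}$ lies in a compact subset of $(0,\infty)$, and that $V_*$ is a real trigonometric polynomial of bounded degree and size.

\begin{lemma}\label{lem:gap}
$(i)$ If $V_*=\e\cos\theta$ with $\e\neq0$, then {\rm(H3)} holds, with $\gamma$ locally uniform in $({\sf b},\e)$.

\noindent
$(ii)$ If $\|V_*\|_{L^\infty}$ is small, the two lowest eigenvalues of $H(\kappa)$ differ by at least $2|\widehat V_*(1)|-C\|V_*\|_{L^\infty}^2$ for all $\kappa$.
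\end{lemma}
\begin{proof}
$(i)$ In the Fourier basis $H(\kappa)$ is a Jacobi matrix with off-diagonal entries $\e/2$. The Wronskian of two eigenvectors with the same eigenvalue is constant and tends to zero, so they are proportional. The eigenvalues are thus simple. They are also continuous in $({\sf b},\e,\kappa)$ and periodic in $\kappa$, which gives the claim.

$(ii)$ The first eigenvalue is maximal and the second is minimal at $\kappa=1/2$, see \cite[Theorem XIII.89]{RS}. There the lowest unperturbed eigenvalue is double, with eigenfunctions $1$ and $e^{-\ii\theta}$. The compression of $V_*$ to this plane has eigenvalues $\widehat V_*(0)\pm|\widehat V_*(1)|$. First order perturbation theory concludes the proof.
\end{proof}

\begin{lemma}\label{lem:bloch}
Assume {\rm(H3)}, and let $|\psi|_L:=\|\langle-\ii\partial_\theta+\kappa\rangle^L\psi\|_{L^2}$. There is a smooth family $\psi_0(\kappa)$, $\kappa\in\R$, of normalized ground states such that, for all $\alpha,L\geq0$ and uniformly in $\kappa$ and $\gamma$,
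$$
|\partial_\kappa^\alpha\cE|+|\partial_\kappa^\alpha\psi_0|_L\lesssim\gamma^{-\alpha},\qquad\big|\big(\partial_\kappa^\alpha(H-\cE)_\perp^{-1}\big)\psi\big|_L\lesssim\gamma^{-1-\alpha}|\psi|_L .
$$
\end{lemma}
\begin{proof}
The eigenvalue $\cE$ is bounded. For bounded $\lambda\in\C$ we have the elliptic estimate $|\psi|_{L+2}\lesssim|(H-\lambda)\psi|_L+|\psi|_0$. On the circle $|\lambda-\cE|=\gamma/2$ the resolvent is therefore $O(\gamma^{-1})$ from $|\cdot|_L$ to $|\cdot|_{L+2}$. By the resolvent identity, its $\alpha$-th derivative in $\kappa$ is $O(\gamma^{-1-\alpha})$. Integrating over the circle, we see that the ground state projector $\pi$ satisfies $\partial_\kappa^\alpha\pi=O(\gamma^{-\alpha})$ in each norm $|\cdot|_L$.

Define $\psi_0$ by the unitary transport $\partial_\kappa\psi_0=[\partial_\kappa\pi,\pi]\psi_0$, starting from a normalized ground state at $\kappa=0$. The elliptic estimate gives $|\psi_0|_L\lesssim1$, and the bounds for the derivatives follow by induction. From $\partial_\kappa\cE=\langle(\partial_\kappa H)\psi_0,\psi_0\rangle$ we get $\partial_\kappa^\alpha\cE=O(\gamma^{1-\alpha})$ for $\alpha\geq1$.

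Finally $(H-\cE)_\perp^{-1}=(H-\cE+\gamma\pi)^{-1}(1-\pi)$. The inverse on the right is $O(\gamma^{-1})$ from $|\cdot|_L$ to $|\cdot|_{L+2}$. The derivatives of order $\alpha\geq1$ of $H-\cE+\gamma\pi$ are $O(\gamma^{1-\alpha})$ in the opposite direction. Leibniz' rule gives the last bound.
\end{proof}

\end{document}
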